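\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[HSPDEs with $L^\infty$-diffusion coefficients]{Uniqueness in law for hyperbolic stochastic partial differential equations with $L^{\infty}$-diffusion coefficients}
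\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 60H15, 60H50; Secondary 60G60}
\keywords{Brownian sheet, SDEs on the plane, wave equations, measurable coefficients, uniqueness in law}

\begin{document}

\begin{abstract}
We study a hyperbolic stochastic partial differential equation (HSPDE) with multiplicative white noise whose drift and diffusion matrix are both only bounded and measurable, the latter being uniformly elliptic. For one-parameter SDEs, uniqueness in law can fail under these assumptions in dimension three and higher. We prove that on the plane, in every dimension, the law of a solution is determined by its law in an arbitrarily thin neighbourhood of the axes. With Brownian boundary data the equation is therefore weakly well posed without any regularity of the coefficients. With a constant boundary value $x$, a mild Lebesgue point condition at the single point $x$ is enough. The proof has two ingredients: 1) averaging estimates of Davie type, obtained from ellipticity alone, and 2) an algorithm which couples two solutions cell by cell through the averages of their covariances.
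\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\T=[0,T]$ and let $W$ be a $d$-dimensional Brownian sheet. The subject of this paper is the HSPDE
\begin{equation}\label{hspde}
\left\{\begin{array}{l}
\dfrac{\partial^2X(s,t)}{\partial s\partial t}=b(s,t,X(s,t))+\sigma(X(s,t))\dfrac{\partial^2W_{s,t}}{\partial s\partial t},\qquad (s,t)\in\T^2,\\[3mm]
X(s,0)=X(0,t)=x,
\end{array}\right.
\end{equation}
which is the one-dimensional stochastic wave equation in characteristic coordinates. We read it as the SDE in the plane
\begin{equation}\label{sde}
X_{s,t}=x+\int_{[0,s]\times[0,t]}b(z,X_z)\,\dd z+\int_{[0,s]\times[0,t]}\sigma(X_z)\,\dd W_z .
\end{equation}
We ask whether \eqref{sde} determines a unique law when $b$ and $\sigma$ are merely bounded and measurable and $\sigma\sigma^*$ is uniformly elliptic.

Lipschitz coefficients were treated by Cairoli \cite{Ca} and Yeh \cite{Ye81}, and weak existence for continuous coefficients by Yeh \cite{Ye85}. Later work on irregular coefficients has concentrated on the drift, with additive noise. Nualart and Tindel \cite{NT} and Bogso, Dieye and Menoukeu-Pamen \cite{BDM} considered monotone drifts. Bogso, Dieye, Menoukeu-Pamen and Proske \cite{BDMP} constructed a unique strong solution for every bounded measurable $b$ when $\sigma$ is the identity, which is the planar counterpart of the theorems of Zvonkin and Veretennikov. For fractional sheets and more singular drifts see \cite{BHR,BMP}. Girsanov's theorem removes a bounded drift but cannot change $\sigma$, and these results do not apply to an irregular diffusion coefficient.

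For one-parameter SDEs with an elliptic diffusion matrix, uniqueness in law holds under continuity, by the theorem of Stroock and Varadhan \cite{SV}. Measurability suffices for existence \cite{Kr}, but Nadirashvili \cite{Na} showed that it does not suffice for uniqueness when $d\ge3$; see also Safonov \cite{Sa}.

For SPDEs driven by space-time white noise even H\"older coefficients are difficult. Mytnik and Perkins \cite{MP} proved pathwise uniqueness for the heat equation above the exponent $3/4$. For nondegenerate coefficients, Han proved uniqueness in law for wave equations on an interval above $3/4$ \cite{Han1}. For the scalar heat equation he then reached all exponents above $2/3$ \cite{Han2}, and recently every positive exponent \cite{Han3}. These theorems require H\"older continuity everywhere. We know of no published uniqueness theorem for \eqref{sde} that allows a discontinuous $\sigma\sigma^*$.

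We show that Nadirashvili's phenomenon cannot occur in the interior of the plane. For any measurable elliptic $\sigma$ and any $d$, two solutions with the same law near the axes have the same law everywhere. This has two consequences. With Brownian boundary data, the equation is well posed for \emph{all} such $\sigma$. For \eqref{sde} itself, it is well posed as soon as $\sigma\sigma^*$ satisfies a condition at the one point $x$, much weaker than H\"older continuity at that point.

The reason is the following. The martingale $t\mapsto X_{s,t}$ has covariance density $\int_0^s\sigma\sigma^*(X_{r,t})\,\dd r$. Thus each parameter sees the coefficient only after it has been averaged along a rough path in the other parameter. Although that path is itself governed by $\sigma$, ellipticity turns out to be enough for the averaging to take place.

Several ideas in the proof come from earlier work. Keeping a smooth companion close to a given solution by a drift that is later removed by Girsanov's theorem is the generalized coupling method \cite{HMS,KS}, applied to SPDEs in \cite{Han1,Han2,Han3}. In \cite{Han3} the two noises are coupled through a Haar factorization, so that only signed averages of the covariance difference matter; our Cholesky factors play the same role. The averaging bounds are modelled on those of Davie \cite{Da} and \cite{BDMP}. We derive them by freezing coefficients, as in \cite{FP,DR}, and by an elementary form of stochastic sewing \cite{Le}. The ingredients specific to the present problem are a renewal inequality that produces regularity from ellipticity, a coupling of cells that is accurate beyond the Gaussian approximation, and a feedback spread along hyperbolas.

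Section \ref{sec:def} contains the definitions and the main results. Section \ref{sec:basic} states the basic estimates and describes the coupling algorithm. The main results are deduced from them in Section \ref{sec:main}, and the estimates are proved in Section \ref{sec:proofs}. Two standard arguments are recalled in the Appendix.

\section{Definitions and main results}\label{sec:def}

\subsection{Weak solutions to SDEs in the plane}
A filtration is a family $(\F_{s,t})$ of complete $\sigma$-algebras that is nondecreasing in each parameter. Put $\F^*_{s,t}=\F_{s,T}\vee\F_{T,t}$. For a rectangle $R=]s_0,s]\times]t_0,t]$ we write $\F_R^*=\F^*_{s_0,t_0}$ and
\[
f(R)=f_{s,t}-f_{s_0,t}-f_{s,t_0}+f_{s_0,t_0}.
\]

\begin{defi}
An $(\F_{s,t})$-Brownian sheet is a continuous adapted $\R^d$-valued process $W$, vanishing on the axes, such that each $W(R)$ has law $\mathcal N(0,|R|I)$ and is independent of $\F^*_R$. A weak solution to \eqref{sde} consists of a filtered probability space, such a sheet $W$, and a continuous adapted process $X$ satisfying \eqref{sde}.
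\end{defi}

No commutation property of the filtration is assumed. We use one basic fact about stochastic integrals \cite{CW}. If $\sigma_z$ is bounded and adapted and $N=\int\sigma_z\,\dd W_z$, then $t\mapsto N(]s_0,s]\times]t_0,t])$ is a continuous $(\F^*_{s_0,t})_{t\ge t_0}$-martingale with covariance density $\int_{s_0}^s\sigma_{r,t}\sigma_{r,t}^*\,\dd r$. The same holds with the parameters exchanged.

\subsection{Main results}
Fix $0<\lambda\le1\le\Lambda$, and let $\Sb$ be the set of symmetric matrices $A$ with $\lambda I\le A\le\Lambda I$. Our standing assumption is:
\begin{itemize}
\item[(A)] $b:\T^2\times\R^d\to\R^d$ and $\sigma:\R^d\to\R^{d\times d}$ are bounded Borel functions, and $a=\sigma\sigma^*$ takes its values in $\Sb$.
\end{itemize}
Let $P_A$ denote convolution with $\mathcal N(0,A)$. Put $\varphi^{(\ell)}=P_{\ell^2I}\varphi$ and $\varphi^{(0)}=\varphi$. For $0<\tau<T$ let $\Lc_\tau=\{(s,t)\in\T^2:\ s\wedge t\le\tau\}$.

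\begin{defi}
The point $x$ is regular for $a$ if there is a matrix $a_*$ such that, for every $m\ge1$,
\[
r^{-d}\int_{|y-x|\le r}|a(y)-a_*|\,\dd y=O(|\log r|^{-m})\quad\text{as }r\to0 .
\]
\end{defi}

\begin{theorem}\label{thm:main}
Assume (A). For every $x\in\R^d$ the SDE \eqref{sde} has a weak solution. Moreover:
\begin{enumerate}
\item[(i)] Two weak solutions whose restrictions to $\Lc_\tau$ have the same law for some $\tau>0$ have the same law on $\T^2$.
\item[(ii)] If $x$ is regular for $a$, all weak solutions have the same law. For $b=0$ this law is the limit, as $v\to0$, of the laws of the strong solutions with diffusion coefficient $(a^{(v)})^{1/2}$.
\end{enumerate}
\end{theorem}

In the next theorem the boundary values on the two sides issuing from $(\tau,\tau)$ are independent Brownian motions started from a common Gaussian point.

\begin{theorem}\label{thm:brown}
Assume (A), and let $x\in\R^d$ and $0<\tau<T$. The equation on $[\tau,T]^2$
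\[
X_{s,t}=x+W_{s,\tau}+W_{\tau,t}-W_{\tau,\tau}+\int_{[\tau,s]\times[\tau,t]}\big(b(z,X_z)\,\dd z+\sigma(X_z)\,\dd W_z\big)
\]
has a weak solution, and it is unique in law.
\end{theorem}

\begin{remark}
The point $x$ is regular if $|a(y)-a(x)|\le C|y-x|^\gamma$ for some $\gamma>0$, whatever $a$ does elsewhere. If $a\in W^{\gamma,1}_{loc}$ for some $\gamma\in(0,1)$, for instance if $a$ is locally of bounded variation, then almost every $x$ is regular. Indeed, $\int_{|y-x|\le1}|a(y)-a(x)||y-x|^{-d-\gamma}\dd y$ is then finite for almost every $x$. We do not know whether uniqueness for \eqref{sde} can fail at a point that is not regular.
\end{remark}

After removing the drift, we compare an arbitrary solution $X$ with a solution $Y$ of a mollified equation. There are three steps.

\textbf{\underline{Step 1}:} We show that averaging along a side of length $\eps$ turns $a$ into a Lipschitz function with constant about $\eps^{-1/2}$ (Proposition \ref{prop:avg}).

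\textbf{\underline{Step 2}:} We cut the domain into cells of relative size $\eps$. The increments across a cell are Gaussian up to a relative error $\eps^{1/2}$ (Proposition \ref{prop:gauss}). This accuracy is exactly critical: combined with the Lipschitz constant of Step 1, it would give a Girsanov cost of order one. We show that the leading non-Gaussian corrections for $X$ and $Y$ cancel, which improves the error to $\eps^{1/2+\nu}$ (Proposition \ref{prop:couple}).

\textbf{\underline{Step 3}:} A drift, small in $L^2$, keeps the accumulated error below the level needed in Step 2. Girsanov's theorem then identifies the law of $X$ (Proposition \ref{prop:compare}).

\section{Basic estimates and preliminary results}\label{sec:basic}

All results of this section are proved in Section \ref{sec:proofs}. Constants depend only on $d,\lambda,\Lambda$ and on the exponents involved.

\subsection{Averaging estimates}
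Let $\Sf$ be the class of continuous adapted processes
\[
X_{s,t}=x+\int_{[0,s]\times[0,t]}\alpha_z^{1/2}\,\dd W_z
\]
defined on some rectangle $[0,T_1]\times[0,T_2]$, where
\[
\alpha_{s,t}=a_{\rm out}(X_{s,t})\ \text{ if }s>\tau_1\text{ and }t>\tau_2,\qquad \alpha_{s,t}=a_{\rm in}(X_{s,t})\ \text{ otherwise}.
\]
Here $\tau_1,\tau_2\ge0$ and the Borel functions $a_{\rm in},a_{\rm out}:\R^d\to\Sb$ are arbitrary. We keep writing $T$ for $T_1$ or $T_2$ in the filtration. The class is invariant under the exchange of $s$ and $t$ and under the scalings
\begin{equation}\label{scaling}
X\longmapsto (s_0t_0)^{-1/2}(X_{s_0s,\,t_0t}-x).
\end{equation}

Let $\B_\ell$ be the space of bounded functions whose spectrum lies in $\{1/2\le\ell|\xi|\le2\}$. The choice of this annulus affects only constants.

\begin{prop}\label{prop:renewal}
There are $\theta,\theta'\in(0,1)$ with the following properties. For every adapted $\Sb$-valued field $\alpha$, every rectangle $R$ and every $\F^*_R$-measurable $\psi\in\B_\ell$,
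\begin{equation}\label{renewal}
\Big|\E\Big[\psi\Big(\int_R\alpha_z^{1/2}\dd W_z\Big)\Big|\F_R^*\Big]\Big|\le C\|\psi\|_\infty\big(\ell^2/|R|\big)^{\theta}.
\end{equation}
For $X\in\Sf$ and Borel $\varphi:\R^d\to[0,1]$,
\begin{equation}\label{density}
\E\,\varphi(X_{s,t})\le C\big((st)^{-d/2}\|\varphi\|_{L^1}\big)^{\theta'} .
\end{equation}
\end{prop}

In the rest of this section $X\in\Sf$ has $x=0$ and $\tau_1,\tau_2\le1$, and $Q=I_0\times J_0\subset[1,2]^2$ is a square of small side $\eps$ in its domain. For a random variable $U$ and a number $u$ we write $U\lesssim u$ if
\[
\|U\|_{L^p(\Omega)}\le C_{p,\kappa}\,\eps^{-\kappa}u\qquad\text{for all }p\ge2\text{ and }\kappa>0 .
\]
Such bounds can be multiplied, and they survive a maximum over $\eps^{-O(1)}$ variables. They imply $|U|\le\eps^{-\kappa}u$ outside an event of probability smaller than any power of $\eps$.

Let $(s_0,t_0)$ be the lower left corner of $Q$. The \emph{entry data} of $X$ are its values on the left and lower sides of $Q$. They determine the \emph{frozen field}
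\[
X^Q_{s,t}=X_{s,t_0}+X_{s_0,t}-X_{s_0,t_0}.
\]
For $s\in I_0$ we set
\[
\mathrm{Av}(\varphi)=\sup_{J\subset J_0}\ \sup_{|y|\le\eps^{-11}}|J|^{-1/2}\Big|\int_J\varphi(X_{s,t}+y)\,\dd t\Big| ,
\]
where $J$ ranges over intervals.

\begin{prop}\label{prop:avg}
Let $a:\R^d\to\Sb$ be any Borel function, $s\in I_0$ and $\eps^{11/10}\le\ell\le\ell'\le1$. The following bounds hold, as do those with $s$ and $t$ exchanged.
\begin{enumerate}
\item[(a)] $\mathrm{Av}(\nabla a^{(\ell)})\lesssim1$, \ $\mathrm{Av}(\nabla^2a^{(\ell)})\lesssim\ell^{-1}$, \ and $\mathrm{Av}(a^{(\ell)}-a^{(\ell')})\lesssim\ell'$.
\item[(b)] For every rectangle $R\subset Q$, $\int_R(a^{(\ell)}-a^{(\ell')})(X^Q_z)\,\dd z\lesssim\eps\,\ell'^2$.
\item[(c)] Let $0<h\le1$, let $J\subset J_0$ be an interval, and let $\zeta:J\to\R^d$ be $\F_{s-h,T}$-measurable with $\int_J|\zeta_t|^2\dd t\le\Upsilon^2$ for a constant $\Upsilon$. Then
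\[
\sup_{|y|\le\eps^{-11}}\Big|\int_J\big[a^{(\ell)}(X_{s,t}+y+\zeta_t)-a^{(\ell)}(X_{s,t}+y)\big]\dd t\Big|\lesssim h^{-3/2}\Upsilon .
\]
\end{enumerate}
\end{prop}

\subsection{A Gaussian description of one cell}
Let $\Hc_k^Q\subset L^2(Q;\R^d)$ be the space of functions $p(s)+q(t)$ with $p$ and $q$ constant on each of the $2^k$ dyadic subintervals of the corresponding side. The constants and the Haar functions of $s$ and of $t$ form an orthonormal basis $(\psi_l)$ of $\bigcup_k\Hc^Q_k$. We order it so that each $\Hc_k^Q$ is spanned by an initial segment.

A \emph{signal} on $Q$ is a linear form $e$ on $\bigcup_k\Hc_k^Q$, identified with the sequence $(e(\psi_l))$. Let $|e|_{k,Q}$ be the norm of its restriction to $\Hc_k^Q$, and put
\[
\|e\|_Q^2=\sum_{k\ge0}2^{-15k/8}|e|_{k,Q}^2 .
\]
These definitions make sense for rectangles and are invariant under \eqref{scaling}. The main example is
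\[
N_Q^X(\psi)=\int_Q\psi\cdot\alpha_z^{1/2}\dd W_z,
\]
which records the increments that $Q$ adds to its upper and right sides. A signal on a dyadic subsquare of $Q$ is also a signal on $Q$, by restriction of test functions.

For a symmetric matrix field $\phi$ on $Q$, let $[\phi]_{k,Q}$ be the Hilbert--Schmidt norm of the matrix $(\int_Q\psi_l\cdot\phi\,\psi_{l'})$ restricted to $\Hc_k^Q$. Let $\phi_{k,k'}$ be obtained by averaging $\phi$ over the rectangles of the $2^k\times2^{k'}$ grid of $Q$. For functions on an interval or a rectangle, $\|\cdot\|$ denotes the $L^2$ norm for \emph{normalized} Lebesgue measure.

For an $\Sb$-valued field $\sa$, let $L_Q(\sa)$ be the lower triangular Cholesky factor of the matrix $(\int_Q\psi_l\cdot\sa\,\psi_{l'})$. Its finite sections are the Cholesky factors of the finite sections of that matrix.

\begin{lemma}\label{lem:cell}
\begin{enumerate}
\item[(i)] $[\phi]_{k,Q}\le C\big(2^{k/2}\|\phi_{k,0}\|+2^{k/2}\|\phi_{0,k}\|+\|\phi_{k,k}\|\big)$.
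\item[(ii)] Fix any finite orthonormal family in $L^2(Q;\R^d)$. Let $L_1,\dots,L_4$ be the Cholesky factors of $\Sb$-valued fields $\sa_1,\dots,\sa_4$ for this family, and let $[\cdot]$ be the corresponding Hilbert--Schmidt norm. Then $L_1$ and $L_1^{-1}$ have operator norm at most $C$, $\|L_1-L_2\|_{HS}\le C[\sa_1-\sa_2]$, and
\begin{multline*}
\qquad\|L_1-L_2-L_3+L_4\|_{HS}\le C[\sa_1-\sa_2-\sa_3+\sa_4]\\
+C[\sa_3-\sa_4]\big([\sa_1-\sa_3]+[\sa_2-\sa_4]\big).
\end{multline*}
\item[(iii)] Cut $Q$ into $4^q$ equal squares $Q'$. Let $e_{Q'}$ be a signal on $Q'$ that is measurable at the upper right corner of $Q'$ and centred given $\F^*_{Q'}$. Then, for $p\ge2$,
\[
\Big\|\,\big\|\textstyle\sum_{Q'}e_{Q'}\big\|_Q\Big\|_{L^p(\Omega)}\le C_p\max_{Q'}\big\|\,\|e_{Q'}\|_{Q'}\big\|_{L^p(\Omega)}.
\]
\item[(iv)] Let $e$ be the signal given by the increments of a continuous field $f$. Put $S=f(Q)$ and $B(t)=f(I_0\times]t_0,t])-\frac{t-t_0}{|J_0|}S$. Let $B^k$ be the linear interpolation of $B$ on the $2^k$ dyadic intervals, so that $B^0=0$. Then
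\[
|S|\le C|Q|^{1/2}\|e\|_Q,\qquad\|B-B^k\|\le C2^{-k/16}|Q|^{1/2}\|e\|_Q .
\]
\end{enumerate}
\end{lemma}

From now on $a$ is the coefficient of $X$ on $Q$. We compare $X$ with a process $Y$ which satisfies, for rectangles $R\subset Q$,
\begin{equation}\label{controlled}
Y(R)=\int_R(a^{(v)})^{1/2}(Y_z)\,\dd W'_z+\int_RH_z\,\dd z,\qquad 0<v\le\eps^2,\quad|H|\le1 .
\end{equation}
Here $H$ and the entry data of $Y$ are measurable for a $\sigma$-algebra $\Pc$, and $W'$ is a Brownian sheet on $Q$ independent of $\Pc$. The filtration of $Y$ on $Q$ is generated by $\Pc$ and $W'$, and $N_Q^Y$ is the signal of the stochastic integral in \eqref{controlled}.

We call $Y$ \emph{admissible} if its law has a density, of $L^2$ norm at most $2$, with respect to the law of an element of $\Sf$ with $x=0$ and $\tau_1,\tau_2\le1$. By the Cauchy--Schwarz inequality, every bound $\lesssim$ for a functional of the path then holds for $Y$ too. This applies in particular to Proposition \ref{prop:avg}(a),(b).

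\begin{prop}\label{prop:gauss}
Let $Q'$ be a dyadic subsquare of $Q$ of side $\eps'$. Put $\ell_{Q'}=\max(v,\eps'\log(1/\eps'))$, with $v=0$ in the case of $X$. There is a sequence $\xi^X_{Q'}$ of independent standard Gaussian variables, measurable at the upper right corner of $Q'$ and independent of $\F^*_{Q'}$, such that
\[
\big\|N^X_{Q'}-L_{Q'}\big(a^{(\ell_{Q'})}(X^{Q'})\big)\xi^X_{Q'}\big\|_{Q'}\lesssim\sqrt{\eps'},
\]
where $\lesssim$ refers to $\eps'$. For a solution $Y$ of \eqref{controlled} there is such a sequence $\xi_{Q'}^Y$, given by a fixed Borel function of $W'$, $H$ and the entry data. The same bound holds for it if $Y$ is admissible.
\end{prop}

\subsection{An algorithm for coupling two solutions in one cell}\label{algo}
Let $\nu>0$ be a small absolute constant, fixed at the end of Section \ref{sec:proofs}. Put
\begin{equation}\label{param}
\rho=\eps^{1/2+\nu},\qquad\eta=\eps^{\nu/50},\qquad\delta=\eta\rho\sqrt\eps,\qquad\mu=\eta^{1/4}\rho .
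\end{equation}
Let $n$ be the power of two with $\eps^{-4\nu}\le n<2\eps^{-4\nu}$, and define $m$ by $2^m=n^{32}$.

Take $Q=[1,1+\eps]^2$. Suppose that $\Pc\subset\F^*_Q$ makes $H$ and the entry data of both processes measurable. We now choose $W'$ as a function of $X$ and of an independent uniform variable.

Cut $Q$ into $n^2$ equal squares $Q'$. Let $\hat a=a^{(\ell_{Q'})}$, which is the same function for $X$ and $Y$, and let $\sa^X=\hat a(X^Q)$ and $\sa^Y=\hat a(Y^Q)$. Put $\Kc_k=\bigoplus_{Q'}\Hc_k^{Q'}$. Let $\tilde L(\sa)$ be the Cholesky factor for an orthonormal basis adapted to the chain
\[
\Hc_0^Q\subset\dots\subset\Hc_m^Q\subset\Kc_m\subset\Kc_{m+1}\subset\cdots .
\]
\begin{enumerate}
\item Form $\mathsf G^X=\sum_{Q'}L_{Q'}(\sa^X)\xi_{Q'}^X$, a linear form on $\bigcup_k\Kc_k$. Given $\Pc$, it is centred Gaussian with covariance $\int_Q\psi\cdot\sa^X\psi'$.
\item Put $\xi^*=\tilde L(\sa^X)^{-1}\mathsf G^X$ and $\mathsf G^Y=\tilde L(\sa^Y)\xi^*$.
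\item Define $\xi^Y_{Q'}$ by $\mathsf G^Y=\sum_{Q'}L_{Q'}(\sa^Y)\xi^Y_{Q'}$. Like $\xi^*$, the family $(\xi_{Q'}^Y)$ is standard Gaussian and independent of $\Pc$.
\item Sample $W'$ from the conditional law of a Brownian sheet, given that the sequences which Proposition \ref{prop:gauss} attaches to it and to the data are these $\xi^Y_{Q'}$. This is possible by the transfer theorem \cite[Theorem 6.10]{Ka}.
\end{enumerate}
Then $W'$ is a Brownian sheet independent of $\Pc$, and we define $Y$ on $Q$ by \eqref{controlled}.

Write $Z=Y-X$, $Z^1(s)=Z_{s,1}-Z_{1,1}$ and $Z^2(t)=Z_{1,t}-Z_{1,1}$.

\begin{prop}\label{prop:couple}
Suppose that $Y$ is admissible. For integers $1\le r\le1/\eps$, let $V_r^1(s)$ be an $\F_{T,1-r\eps/2}$-measurable function and $V_r^2(t)$ an $\F_{1-r\eps/2,T}$-measurable function. Let $G\in\Pc$ be an event on which, for $\iota=1,2$ and all $r$,
\begin{equation}\label{close}
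|Z_{1,1}|+\|Z^1\|+\|Z^2\|\le\delta,\qquad\|V_r^\iota\|\le\delta,\qquad\|Z^\iota-V_r^\iota\|\le\sqrt r\,\eps\rho .
\end{equation}
Then $1_G\|N_Q^Y-N_Q^X\|_Q\lesssim\mu$.
\end{prop}

The last two conditions in \eqref{close} say that most of the entry error was created some distance away from $Q$. This prevents it from resonating with the oscillations of $a(X)$.

\section{Proof of the main results}\label{sec:main}

For a continuous function $y$ on $\Lc_\tau$, extend $y$ to $\T^2$ by solving the driftless equation with the Lipschitz coefficient $(a^{(v)})^{1/2}$ on $[\tau,T]^2$. Let $\mathsf K_{\tau,v}F(y)$ be the expectation of a functional $F$ of the extended path.

\begin{prop}\label{prop:compare}
Let $\eps\to0$ along a sequence. Let $\tau=T(1+\eps)^{-K}$ with an integer $1\le K\le\eps^{-1-\nu/4}$, and let $0<v\le\eps^2\tau$. Let $X\in\Sf$ have a coefficient $a_{\rm in}$ on $\Lc_\tau$ and the coefficient $a$ on $]\tau,T]^2$. Let $Y$ be an adapted solution on $\Lc_\tau$ of a driftless equation with the same $x$ and $W$ and some Borel $\Sb$-valued coefficient. Assume that $\sup_{\Lc_\tau}|Y-X|\to0$ in probability and that
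\begin{equation}\label{layer}
\Pb\big(|Y_{s,t}-X_{s,t}|\le\eps^2\sqrt{st}\ \text{ whenever }s\wedge t=\tau\big)\to1 .
\end{equation}
Then $\E F(X)-\E\,\mathsf K_{\tau,v}F(Y)\to0$ for every bounded Lipschitz $F$ on $C(\T^2;\R^d)$.
\end{prop}

\begin{proof}
Put $s_i=\tau(1+\eps)^i$, $I_i=[s_i,s_{i+1}]$ and $Q_{ij}=I_i\times I_j$ for $0\le i,j<K$. The scaling \eqref{scaling} maps $Q_{ij}$ to $[1,1+\eps]^2$. It divides values by $\sqrt{s_is_j}$, multiplies drifts by $\sqrt{s_is_j}$, and turns $v$ into a number at most $\eps^2$.

Attach an independent uniform variable $U_{ij}$ to each cell and order the cells lexicographically. Let $\Pc_{ij}$ be generated by $\F^*_{\tau,\tau}$ and by $\F_{s_{i'+1},s_{j'+1}}$ and $U_{i'j'}$ for the preceding cells. When we apply Section \ref{sec:basic} to $X$, we enlarge its filtration by all the $U_{ij}$; it remains in $\Sf$.

We extend $Y$ cell by cell with the algorithm of Section \ref{algo}. The drift on $Q_{ij}$ is $H=1_{G_{ij}}H_{ij}$, where $H_{ij}$ and the event $G_{ij}$ are $\Pc_{ij}$-measurable and are defined below. The errors
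\[
E_{ij}=1_{G_{ij}}\big(N^Y_{Q_{ij}}-N^X_{Q_{ij}}\big)
\]
are then martingale differences in the lexicographic order.

\smallskip
\emph{The feedback.} Let $S_{ij}$ and $B_{ij}(t)$ be associated with $E_{ij}$ as in Lemma \ref{lem:cell}(iv), and let $\tilde B_{ij}(s)$ be the analogue in the other direction. Choose $k_1$ with $\eta^{-16}\le2^{k_1}<2\eta^{-16}$. Write $B^{\rm lo}=B^{k_1}$ and $B^{\rm hi}=B-B^{\rm lo}$, and likewise for $\tilde B$. These quantities are zero for negative indices.

Let $M=\eta^2/\eps$. Let $\chi$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put
\[
\Gamma(k,l)=\chi\big((k+1)(l+1)/M\big)\quad\text{for }k,l\ge0,
\]
and $\Gamma=0$ otherwise. Let $\nabla_1,\nabla_2$ be the backward differences. Then $\nabla_1\nabla_2\Gamma(0,0)=1$. At the other points $\nabla_1\nabla_2\Gamma$ is $O(1/M)$, and it is nonzero at $O(M\log M)$ of them. Also $|\nabla_2\Gamma(k,l)|\le C/(l+1)$. Hence
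\begin{equation}\label{green}
\begin{gathered}
\sum_{k,l}\Gamma^2\le CM\log M,\qquad\sum_{(k,l)\ne(0,0)}(\nabla_1\nabla_2\Gamma)^2\le\frac{C\log M}M,\\
\sum_{k\ge1}(\nabla_1\Gamma(k,0))^2\le\frac CM,\qquad\sum_l(\nabla_2\Gamma(k,l))^2\le C\,1_{\{k\le M\}} .
\end{gathered}
\end{equation}
Define
\begin{align*}
H_{ij}(s,t)={}&\frac1{|Q_{ij}|}\sum_{(k,l)\ne(0,0)}\nabla_1\nabla_2\Gamma(k,l)\,S_{i-k,j-l}\\
&+\frac1{|I_i|}\sum_{k\ge1}\nabla_1\Gamma(k,0)\,\partial_tB^{\rm lo}_{i-k,j}(t)+\frac1{|I_j|}\sum_{l\ge1}\nabla_2\Gamma(0,l)\,\partial_s\tilde B^{\rm lo}_{i,j-l}(s).
\end{align*}

Let $Z=Y-X$ and $Z^0_{s,t}=Z_{s,\tau}+Z_{\tau,t}-Z_{\tau,\tau}$. Suppose that $G_{i'j'}$ holds for all $(i',j')\ne(i,j)$ with $i'\le i$ and $j'\le j$. Summing errors and drifts over the cells gives
\begin{equation}\label{corner}
Z_{s_i,s_j}=Z^0_{s_i,s_j}+\sum_{i'<i,\,j'<j}\Gamma(i-1-i',j-1-j')S_{i'j'}
\end{equation}
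and, for $t\in I_j$,
\begin{equation}\label{edge}
Z_{s_i,t}-Z_{s_i,s_j}=Z^0_{s_i,t}-Z^0_{s_i,s_j}+\sum_{i'<i}D_{i'}(t),
\end{equation}
where
\[
D_{i'}(t)=\frac{t-s_j}{|I_j|}\sum_{j'\le j}\nabla_2\Gamma(i-1-i',j-j')S_{i'j'}+\Gamma(i-1-i',0)B^{\rm lo}_{i'j}(t)+B^{\rm hi}_{i'j}(t).
\]
A symmetric formula holds on the lower side. Put $V_r^2=(s_is_j)^{-1/2}\sum_{i'<i-r}D_{i'}$, and define $V_r^1$ symmetrically.

We let $G_{ij}$ be the event that
\begin{itemize}
\item $G_{i'j'}$ holds for all $(i',j')\neq(i,j)$ with $i'\le i$ and $j'\le j$;
\item the rescaled entry data satisfy \eqref{close};
\item $\sqrt{s_is_j}\,\sup|H_{ij}|\le\eps^{\nu/3}$.
\end{itemize}
By induction, $E_{ij}$ is measurable with respect to $\F_{s_{i+1},s_{j+1}}$ and the uniform variables. Since $(1+\eps)^{-r}\le1-r\eps/2$ for $r\le1/\eps$, the functions $V^\iota_r$ have the measurability required in Proposition \ref{prop:couple}.

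\smallskip
\emph{The law of $Y$.} We always have $\int|H|^2\le K^2\eps^2\eps^{2\nu/3}\le\eps^{\nu/6}$. Apply Girsanov's theorem in each cell in turn, conditionally on $\Pc_{ij}$. This gives a probability $\Q$, equal to $\Pb$ on $\F^*_{\tau,\tau}$, under which
\[
W'+\int(a^{(v)})^{-1/2}(Y)H\,\dd z
\]
is a Brownian sheet on $[\tau,T]^2$ independent of $\F^*_{\tau,\tau}$. Moreover $\|\dd\Pb/\dd\Q-1\|_{L^2(\Q)}\to0$.

Under $\Q$ the process $Y$ belongs to $\Sf$, for the filtration generated by the original one on $\Lc_\tau$ and by the new sheet. So $Y$ is admissible in every rescaled cell, and
\begin{equation}\label{lawY}
\E F(Y)-\E\,\mathsf K_{\tau,v}F(Y|_{\Lc_\tau})\to0 .
\end{equation}

\emph{All cells are good.} Proposition \ref{prop:couple} now gives $\|E_{ij}\|_{Q_{ij}}\lesssim\mu$, uniformly in $i,j$. We combine Burkholder's inequality in $L^2(I_j)$ with Lemma \ref{lem:cell}(iv), \eqref{green} and the bound $\sum_{i'<i}s_{i'}\le s_i/\eps$. After division by $\sqrt{s_is_j}$, we obtain the following.
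\begin{itemize}
\item The sum in \eqref{corner}, and the norm of any sum of the $D_{i'}$ over a fixed set of indices, are
\[
\lesssim\eps\mu\big(\sqrt M+2^{-k_1/16}\eps^{-1/2}\big)\le2\eta^{1/4}\delta .
\]
\item The norm of $\sum_{i-r\le i'<i}D_{i'}$ is $\lesssim\sqrt r\,\eps\mu=\eta^{1/4}\sqrt r\,\eps\rho$.
\end{itemize}
A piecewise linear function $f$ on $2^{k_1}$ equal subintervals of $I_j$ satisfies $\sup|f'|\le C2^{3k_1/2}\|f\|/|I_j|$. Therefore
\[
\sqrt{s_is_j}\,\sup|H_{ij}|\lesssim2^{3k_1/2}\frac{\mu}{\eps\sqrt M}\le C\eta^{-25}\eps^{\nu}=C\eps^{\nu/2}.
\]
Each bound is smaller than the corresponding threshold by a positive power of $\eps$. On the event in \eqref{layer} the rescaled $Z^0$ is $O(\eps^2)$, which is much smaller than $\eps\rho$ and $\delta$. There are only $\eps^{-O(1)}$ conditions. By induction on the cells, all the $G_{ij}$ hold with probability tending to one.

In that case $|Z_{s_i,s_j}|\le T\delta$ for all $0\le i,j<K$. By Kolmogorov's criterion the laws of $X$ and $Y$ are tight, so $\sup_{\T^2}|Y-X|\to0$ in probability. Together with \eqref{lawY} this proves the claim.
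\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:brown}]
In Theorem \ref{thm:brown} we extend $X$ by $x+W$ on $\Lc_\tau$. Existence is Lemma \ref{lem:exist}. By Lemma \ref{lem:reduce}, for uniqueness we may assume $b=0$ and $\sigma=a^{1/2}$, so that every solution belongs to $\Sf$.

Fix $\tau$. Apply Proposition \ref{prop:compare} with $\eps=(T/\tau)^{1/K}-1$, $K\to\infty$, $v=\eps^2\tau$, and $Y=X$ on $\Lc_\tau$. We get
\[
\E F(X)=\lim\E\,\mathsf K_{\tau,v}F(X|_{\Lc_\tau}).
\]
The right-hand side depends only on the law of $X$ on $\Lc_\tau$. This proves Theorem \ref{thm:main}(i) and Theorem \ref{thm:brown}.

Now let $x$ be regular and $v\to0$. Put $K=\lfloor\eps^{-1-\nu/4}\rfloor$ and $\tau=T(1+\eps)^{-K}$, so that $|\log\tau|\ge c\eps^{-\nu/4}$. Let $\eps\to0$ so slowly that $v\le\eps^2\tau$. Let $X^v$ be the strong solution with coefficient $(a^{(v)})^{1/2}$ driven by $W$, and take $Y=X^v$ on $\Lc_\tau$.

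Let $(s,t)\in\Lc_\tau$ with $r=\sqrt{st}>0$. For every $p$ we have $\Pb(|X_{s,t}-x|>r|\log r|)\le C_p|\log r|^{-p}$. Apply \eqref{density} to $|a-a_*|$ restricted to the ball of radius $r|\log r|$ around $x$. By regularity,
\[
\E|a(X_{s,t})-a_*|\le C_p|\log r|^{-p}\quad\text{for every }p .
\]
If $\mathcal N$ is an independent standard Gaussian vector, then $Y_{s,t}+v\mathcal N$ satisfies the same tail and density bounds with $r=\max(\sqrt{st},v)$. So the same estimate holds for $\E|a^{(v)}(Y_{s,t})-a_*|$.

The square root is Lipschitz on $\Sb$. Hence Doob's inequality gives, for every $p$,
\[
\E\sup_{s\le s_i}|Y_{s,\tau}-X_{s,\tau}|^2\le C_p\eps^ps_i\tau ,
\]
and symmetrically. A union bound over $i\le K$ yields \eqref{layer}. Also $\sup_{\Lc_\tau}|Y-X|\to0$ in probability, by tightness and because $\tau\to0$. Proposition \ref{prop:compare} gives $\E F(X^v)\to\E F(X)$. The law of $X^v$ does not depend on $X$, so (ii) follows.
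\end{proof}

\section{Proof of preliminary results}\label{sec:proofs}

We use the Littlewood--Paley decomposition $\varphi=\sum_{j\ge0}\Delta_j\varphi$ of a bounded function. Here $\Delta_j\varphi\in\B_{2^{-j}}$ for $j\ge1$, and $\|\nabla^k\Delta_j\varphi\|_\infty\le C_k2^{jk}\|\varphi\|_\infty$ for $j\ge0$. The partial sums converge boundedly and almost everywhere. For $\psi\in\B_\ell$ and $A\ge uI$ we have \cite[Lemmas 2.1 and 2.4]{BCD}
\begin{equation}\label{heat}
\|\nabla^kP_A\psi\|_\infty\le C_k\ell^{-k}e^{-cu/\ell^2}\|\psi\|_\infty .
\end{equation}
The unit ball of $\B_\ell$ is compact for locally uniform convergence. Consequently, conditional bounds that hold for each fixed $\psi$ also hold for random $\psi$ measurable with respect to the conditioning.

\subsection{The averaging estimates}

\begin{proof}[Proof of Proposition \ref{prop:renewal}]
By scaling we take $\ell=\Lambda=1$. Then $B_z=I-\alpha_z$ satisfies $0\le B_z\le qI$ for a constant $q<1$. Choose $\kappa>0$ with $q(1+\kappa)^2<1$. By a partition of unity it suffices to treat $\mathfrak m(D)\psi$, where the smooth multiplier $\mathfrak m$ is supported in a fixed annulus $\mathcal A=\{r_0\le|\xi|\le(1+\kappa)r_0\}$. For a large constant $D_0$ put
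\[
\|\mathfrak m\|_{\mathcal A}=\sum_{|\beta|\le d+1}\frac{D_0^{-|\beta|}}{\beta!}\sup_{\mathcal A}|\partial^\beta\mathfrak m| .
\]
This norm is submultiplicative. If $\mathfrak m$ is supported in $\mathcal A$, then $\|\mathfrak m(D)\psi\|_\infty\le C\|\mathfrak m\|_{\mathcal A}\|\psi\|_\infty$. Let
\[
k(u)=\sup_{0\le B\le qI}\big\|\tfrac12\langle B\xi,\xi\rangle e^{-u|\xi|^2/2}\big\|_{\mathcal A}.
\]
This function decays exponentially, and the limit of $\int_0^\infty k$ as $D_0\to\infty$ is at most $q(1+\kappa)^2$. So we can fix $D_0$, and then $\theta>0$, such that
\[
\bar q:=\frac1{1-\theta}\int_0^\infty k(u)(1+u)^\theta\dd u<1 .
\]

Write $N(R)=\int_R\alpha^{1/2}\dd W$. Let $g(A)$ be the best constant in
\[
|\E[(\mathfrak m(D)\psi)(N(R))|\F_R^*]|\le g(A)\|\mathfrak m\|_{\mathcal A}\|\psi\|_\infty
\]
over all $\alpha$, all $\mathfrak m$ supported in $\mathcal A$, all bounded $\psi$, and all $R$ of area $A$. The function $g$ is bounded.

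Use coordinates in which $R=]0,h]\times]0,w]$. Put $M_r=N(]0,r]\times]0,w])$ and $\varphi=\mathfrak m(D)\psi$. It\^o's formula gives
\[
\E[\varphi(M_h)|\F_R^*]=P_{AI}\varphi(0)-\frac12\int_0^h\!\!\int_0^w\E\big[B_{r,t}:\nabla^2P_{(h-r)wI}\varphi(M_r)\big|\F^*_R\big]\dd t\,\dd r .
\]
Let $R'=]0,r]\times]t,w]$. Both $B_{r,t}$ and $M_r-N(R')$ are $\F^*_{R'}$-measurable, and $\F^*_R\subset\F^*_{R'}$. Condition on $\F^*_{R'}$ and substitute $u=(h-r)w$ and $y=1-t/w$, so that $|R'|=(A-u)y$.

For $\varsigma>0$ let $S_\varsigma=\sup_Ag(A)/((1+A)^{-\theta}+\varsigma)$, which is finite. We obtain
\[
g(A)\le Ce^{-cA}+S_\varsigma\int_0^A\!\!\int_0^1k(u)\big[(1+(A-u)y)^{-\theta}+\varsigma\big]\dd y\,\dd u .
\]
Since $(1+(A-u)y)^{-\theta}\le y^{-\theta}(1+u)^\theta(1+A)^{-\theta}$, it follows that $S_\varsigma\le C+\bar qS_\varsigma$. Letting $\varsigma\to0$ proves \eqref{renewal}.

For \eqref{density}, scale to $s=t=1$. If $\varphi:\R^d\to[0,1]$ is continuous with compact support, then \eqref{renewal} gives
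\[
\E\varphi(X_{1,1})\le C2^{jd}\|\varphi\|_{L^1}+C4^{-j\theta}\quad\text{for all }j\ge0 .
\]
Optimizing in $j$ gives $\Pb(X_{1,1}\in O)\le C|O|^{\theta'}$ for open sets $O$, and hence for Borel sets. Integrating over the level sets of $\varphi$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:sew}
Let $J=[u_0,u_1]$, $w>0$ and $u^-=\max(u-w,u_0)$. Let $(X_u)$ be continuous and adapted to a filtration $(\G_u)$. For $u\in J$ with $u\ge u_0+w$ put
\[
\beta_u=\sup\big\{|\E[\psi(X_u)|\G_{u-w}]|:\ \psi\in\B_\ell,\ \|\psi\|_\infty\le1\big\}.
\]
If $\psi_u\in\B_\ell$ is $\G_{u^-}$-measurable and $\Upsilon^2=\int_J\|\psi_u\|_\infty^2\dd u$, then for $p\ge2$
\[
\Big\|\int_J\psi_u(X_u)\dd u\Big\|_p\le C_p\|\Upsilon\|_{2p}\Big(\sqrt w+\sqrt{|J|}\,\sup_u\|\beta_u\|_{2p}\Big).
\]
\end{lemma}

\begin{proof}
Cut $J$ into consecutive intervals of length $w$. The first contributes at most $\sqrt w\,\Upsilon$. On the others subtract $\E[\psi_u(X_u)|\G_{u-w}]$. The integrals over the even intervals, and those over the odd ones, are then martingale differences whose squares add up to at most $4w\Upsilon^2$. Burkholder's inequality bounds their sums. The subtracted terms contribute at most $\Upsilon(\int\beta_u^2\dd u)^{1/2}$.
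\end{proof}

To estimate $\beta_u$ we use It\^o's formula in the following form. If $M$ is a continuous martingale with covariance density $\mathsf A_r$ and $\bar{\mathsf A}\ge0$ is $\G_{u'}$-measurable, then
\begin{multline}\label{ito}
\E[\psi(M_u)|\G_{u'}]=P_{(u-u')\bar{\mathsf A}}\psi(M_{u'})\\
+\frac12\int_{u'}^u\E\big[(\mathsf A_r-\bar{\mathsf A}):\nabla^2P_{(u-r)\bar{\mathsf A}}\psi(M_r)\big|\G_{u'}\big]\dd r .
\end{multline}

\begin{lemma}\label{lem:modulus}
Let $X\in\Sf$ and $A_{s,t}=\int_0^s\alpha_{r,t}\dd r$. If $0\le\gamma<3/5$ and $0<t'<t$ lie on the same side of $\tau_2$, then
\[
\|A_{s,t}-A_{s,t'}\|_p\le C_{p,\gamma}\,s\,(1-t'/t)^{\gamma/2}.
\]
\end{lemma}

\begin{proof}
The statement is trivial for $\gamma=0$. We assume it for $\gamma$, all $p$ and all of $\Sf$, and prove it for $0<\gamma'<\min(\gamma+\theta/5,3/5)$. Finitely many such steps then suffice.

Exchange the parameters, cut the range of integration into dyadic intervals, and rescale each of them by \eqref{scaling}. It remains to prove
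\begin{equation}\label{modgoal}
\Big\|\int_J[\varphi(X_{s',u})-\varphi(X_{s,u})]\dd u\Big\|_p\le C|s-s'|^{\gamma'/2}.
\end{equation}
Here $s,s'\in[1/2,1]$, $\varphi$ is one of the two coefficients, and $J\subset[1/2,1]$ is an interval lying on one side of $\tau_2$.

Take $\G_u=\F_{T,u}$, a small $\ell$, and $w=\ell^{6/5}$. We estimate $\beta_u$ for the process $X_{s,\cdot}$. Let $s_1=s-\ell^{3/5}$ and $u'=u-\ell^{2-\kappa}$, with $\kappa>0$ small. Use \eqref{ito} with $\bar{\mathsf A}=A_{s_1,u'}\ge\lambda I/4$ and $\|\psi\|_\infty\le1$, and then condition on $\G_{u-w}$. By \eqref{heat} the first term is at most $Ce^{-c\ell^{-\kappa}}$, and
\[
\|\nabla^2P_{(u-r)\bar{\mathsf A}}\psi\|_\infty\le C\ell^{-2}e^{-c(u-r)/\ell^2},
\]
whose integral in $r$ is bounded.

Write $A_{s,r}-\bar{\mathsf A}=(A_{s_1,r}-\bar{\mathsf A})+O(\ell^{3/5})$, and let $R=]s_1,s]\times]u-w,r]$. The variables $A_{s_1,r}$, $\bar{\mathsf A}$ and $X_{s,r}-X(R)$ are $\F^*_R$-measurable. Moreover $\G_{u-w}\subset\F_R^*$ and $|R|\ge\ell^{9/5}/2$. So \eqref{renewal} gains a factor $\ell^{\theta/5}$ in the term containing $A_{s_1,r}-\bar{\mathsf A}$. By the induction hypothesis,
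\[
\|\beta_u\|_p\le C\big(\ell^{3/5}+\ell^{\theta/5}\ell^{(2-\kappa)\gamma/2}\big)\le C\ell^{\gamma'} .
\]
Lemma \ref{lem:sew} now gives $\|\int_J\psi_u(X_{s,u})\dd u\|_p\le C\|\Upsilon\|_{2p}\ell^{\gamma'}$. For $\ell$ of order one this bound is trivial.

By \eqref{density} we may expand $\varphi$ in \eqref{modgoal} into its blocks. Put $\omega=|s-s'|^{1/2}$ and $\ell=2^{-j}$. If $\ell\le\omega$, we bound the two terms separately and get $C\ell^{\gamma'}$. If $\ell>\omega$ and $j\ge1$, put $D_u=X_{s',u}-X_{s,u}$ and take
\[
\psi_u=\Delta_j\varphi(\cdot+D_{u^-})-\Delta_j\varphi .
\]
Then $\|\Upsilon\|_{2p}\le C\omega/\ell$. Replacing $D_u$ by $D_{u^-}$ costs at most $C\ell^{-1}\omega\sqrt w$. So this block contributes $C\omega\ell^{\gamma'-1}$. The block $j=0$ contributes $C\omega$. Summing over $j$ gives \eqref{modgoal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:avg}]
Let $\eps^{6/5}\le\ell_0\le1$, $0<h\le1$ and $\G_u=\F^*_{s-h,u}$. The path $X_{s-h,\cdot}$ is known at time zero for this filtration. The difference $X_{s,u}-X_{s-h,u}$ is a martingale with covariance density $A_{s,u}-A_{s-h,u}\ge\lambda hI$.

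Take $w=\eps^{-\kappa}\ell_0^2/h$, and apply \eqref{ito} with this density frozen at $u'=u-w$. By \eqref{heat} and Lemma \ref{lem:modulus} with $\gamma=7/12$,
\[
\|\beta_u\|_p\le Ce^{-c\eps^{-\kappa}}+Ch^{-1}w^{7/24}.
\]
Note that $\sqrt\eps\,\ell_0^{7/12}\le\ell_0$. So Lemma \ref{lem:sew} gives, for $J\subset J_0$, every $\kappa>0$ and $\G_{t_0}$-measurable $\psi_u\in\B_{\ell_0}$,
\begin{equation}\label{basic}
\Big\|\int_J\psi_u(X_{s,u})\dd u\Big\|_p\le C_{p,\kappa}\,\eps^{-\kappa}h^{-3/2}\ell_0\,\|\Upsilon\|_{2p}.
\end{equation}

Take $h=1$ and $\psi_u=\psi(\cdot+y)$, and let $y$ and the endpoints of $J$ run through grids of mesh $\eps^{10}$. Intervals shorter than $\ell_0^2$ are bounded trivially. We obtain $\mathrm{Av}(\psi)\lesssim\ell_0\|\psi\|_\infty$ for $\psi\in\B_{\ell_0}$. Now
\[
\|\Delta_ja^{(\ell)}\|_\infty\le Ce^{-c4^j\ell^2},\qquad\|\Delta_j(a^{(\ell)}-a^{(\ell')})\|_\infty\le C\min\big(4^j\ell'^2,e^{-c4^j\ell^2}\big).
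\]
The blocks with $2^{-j}<\eps^{6/5}$ and their derivatives are therefore smaller than any power of $\eps$. The block $j=0$ is bounded trivially. Summing the remaining $O(|\log\eps|)$ blocks proves (a).

For (c), apply \eqref{basic} to $\psi_u=\Delta_ja^{(\ell)}(\cdot+y+\zeta_u)-\Delta_ja^{(\ell)}(\cdot+y)$, whose norm is at most $C2^j|\zeta_u|$. Then sum over $j$ and use the same grid in $y$.

For (b), let $R=I\times J$ and $\psi\in\B_{\ell_0}$ with $\|\psi\|_\infty\le1$. Put $\Psi(y)=\int_J\psi(X_{s_0,t}+y)\dd t$, so that
\[
\int_R\psi(X^Q_z)\dd z=\int_I\Psi(X_{s,t_0}-X_{s_0,t_0})\dd s .
\]
Let $\chi_0$ be a Schwartz function with $\chi_0(0)=1$ and spectrum in the unit ball. Replacing $\Psi$ by $\tilde\Psi=\chi_0(\eps^{10}\cdot)\Psi$ changes the right-hand side by a quantity $\lesssim\eps^{10}$. The function $\tilde\Psi$ is $\F_{s_0,T}$-measurable, its spectrum lies in a slightly larger annulus, and $\|\tilde\Psi\|_\infty\lesssim\ell_0\sqrt\eps$. So \eqref{basic} in the $s$-direction, with $h=1$, gives $\int_R\psi(X^Q)\lesssim\eps\ell_0^2$. Summing over the blocks proves (b).
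\end{proof}

\subsection{The Gaussian description}

\begin{proof}[Proof of Lemma \ref{lem:cell}]
(i) The projection on $\Hc_k^Q$ is at most the sum of the projections on step functions of $s$ and on step functions of $t$. In the bases of normalized indicator functions, the two diagonal blocks of $\phi$ have squared norms $2^k\|\phi_{k,0}\|^2$ and $2^k\|\phi_{0,k}\|^2$. Each off-diagonal block has squared norm $\|\phi_{k,k}\|^2$.

(ii) The matrices $\Sigma=LL^*$ lie in the convex set $\{\lambda I\le\Sigma\le\Lambda I\}$. We have $\dd L=L\,\Phi(L^{-1}\dd\Sigma\,L^{-*})$, where $\Phi$ keeps the lower triangle and halves the diagonal. The map $\Phi$ is a contraction for the Hilbert--Schmidt norm. Hence the first two derivatives of $\Sigma\mapsto L$ are bounded in that norm, independently of the dimension. The inequalities follow from the mean value theorem.

(iii) If $\psi\in\Hc_k^Q$, then $\psi|_{Q'}\in\Hc^{Q'}_{(k-q)_+}$ and
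\[
\int_{Q'}|\psi|^2\le C2^{-q}\min(1,2^{k-q})\int_Q|\psi|^2 .
\]
Summing over $k$ gives $\|e_{Q'}\|_Q\le C2^{-q}\|e_{Q'}\|_{Q'}$. In lexicographic order the $e_{Q'}$ are martingale differences, and Burkholder's inequality in Hilbert space applies.

(iv) The first bound is immediate. The function $B^k-B^{k-1}$ is the primitive of one Haar level of $e$, so its norm is at most $C2^{-k}|Q|^{1/2}|e|_{k,Q}\le C2^{-k/16}|Q|^{1/2}\|e\|_Q$. Now sum over the levels.
\end{proof}

The next computation will be used twice. Let $Q'=I\times J\subset Q$ be a square of side $\eps'$, and let $\varphi=a^{(\ell)}$ with $\eps^{11/10}\le\ell\le1$. Consider two fields on $Q'$,
\[
F=f(s)+g(t),\qquad F'=F+U^1(s)+U^2(t).
\]
Suppose that, up to additive constants, each of the paths $f$, $g$, $f+U^1$, $g+U^2$ is the restriction of $X$ or of an admissible $Y$ to a given line of $Q$. By Proposition \ref{prop:avg}(a) there is $\Xi\lesssim1$ such that each such restriction $p$ satisfies
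\begin{equation}\label{lip}
\Big|\int_{J'}[\varphi(p(r)+y)-\varphi(p(r)+y')]\dd r\Big|\le\Xi\,|J'|^{1/2}|y-y'|
\end{equation}
on all subintervals $J'$, whenever $|y|\le\eps^{-10}$. For $|y-y'|>1$ this is trivial. The restriction on $y$ is harmless. Indeed, the event that $X$ or $Y$ exceeds $1/\eps$ on $Q$ has probability smaller than any power of $\eps$, and on it we can use $[\phi]_{k,Q'}\le C2^{k/2}\|\phi\|_\infty$.

Let $\phi=\varphi(F')-\varphi(F)$ and let $V=V(t)$ be arbitrary. Then
\begin{multline*}
\phi=[\varphi(F')-\varphi(F+U^2)]+[\varphi(F+U^2)-\varphi(F+V)]\\+[\varphi(F+V)-\varphi(F)].
\end{multline*}
Average the first bracket in $t$ and the second in $s$, using \eqref{lip} and Jensen's inequality. With $V=0$ for the first line, and norms taken on $Q'$, we get
\begin{equation}\label{mismatch}
\begin{aligned}
\|\phi_{k,k}\|&\le\Xi\,(2^k/\eps')^{1/2}(\|U^1\|+\|U^2\|),\\
\|\phi_{k,0}\|&\le\frac{\Xi}{\sqrt{\eps'}}\big(\|U^1\|+2^{k/2}\|U^2-V\|\big)+\sup_{s\in I}\frac1{\eps'}\Big|\int_J[\varphi(F+V)-\varphi(F)]\dd t\Big| .
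\end{aligned}
\end{equation}
There is a symmetric bound for $\phi_{0,k}$.

\begin{lemma}\label{lem:nested}
Let $Q'\subset Q$ be a square of side $\eps/n'$ and let $\eps^{11/10}\le\ell\le1$. For $X$, and for an admissible $Y$,
\[
\big[a^{(\ell)}(X^{Q'})-a^{(\ell)}(X^Q)\big]_{k,Q'}\lesssim\sqrt{n'\eps}\;2^{3k/4}.
\]
\end{lemma}

\begin{proof}
Let $(s_0',t_0')$ be the lower left corner of $Q'$. Then $X^{Q'}-X^Q=U^1(s)+U^2(t)$, where
\begin{equation}\label{UU}
U^1(s)=X(]s_0,s]\times]t_0,t_0']),\qquad U^2(t)=X(]s_0,s_0']\times]t_0',t]).
\end{equation}
By the Burkholder--Davis--Gundy inequality, for $\iota=1,2$,
\begin{equation}\label{Ubound}
\sup|U^\iota|\lesssim\eps,\qquad U^\iota(r)-U^\iota(r')\lesssim\sqrt{\eps|r-r'|}.
\end{equation}
Let $V$ be the step function that agrees with $U^2$ at the left endpoints of $2^{\lfloor k/2\rfloor}$ equal subintervals of $J$. Then $\|U^2-V\|\lesssim\eps2^{-k/4}$. By \eqref{lip} on each subinterval, the last term in \eqref{mismatch} is $\lesssim\sqrt{n'\eps}\,2^{k/4}$. Hence $\|\phi_{k,0}\|+\|\phi_{0,k}\|\lesssim\sqrt{n'\eps}\,2^{k/4}$ and $\|\phi_{k,k}\|\lesssim\sqrt{n'\eps}\,2^{k/2}$. Lemma \ref{lem:cell}(i) concludes the proof.
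\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
We write $X$ for either process. For a dyadic subsquare $R$ of $Q'$ let $\sa_R=a^{(\ell_R)}(X^R)$, and let $\hat R$ be its parent. Fix a large depth $r$. For $R$ of depth $r$ define $\xi_R$ by
\[
(L_R(\sa_R)\xi_R)(\psi)=\int_R\psi\cdot\sa_R^{1/2}\dd W .
\]
For larger squares define it recursively by
\[
L_{\hat R}(\sa_{\hat R})\xi_{\hat R}=\sum_{R\text{ child of }\hat R}L_R(\sa_{\hat R})\xi_R .
\]
By induction, each $\xi_R$ is a standard Gaussian sequence, independent of $\F_R^*$ and measurable at the upper right corner of $R$. Indeed, the sequences of the four children are then jointly independent of $\F^*_{\hat R}$ and of each other. So the right-hand side is conditionally Gaussian with covariance $\int_{\hat R}\psi\cdot\sa_{\hat R}\psi'$.

Let $\tilde\sa$ be equal to $\sa_R$ on each square $R$ of depth $r$. By telescoping,
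\begin{equation}\label{telescope}
N_{Q'}-L_{Q'}(\sa_{Q'})\xi_{Q'}=e_*+\sum_{l=1}^r\ \sum_{R\text{ of depth }l}\big(L_R(\sa_R)-L_R(\sa_{\hat R})\big)\xi_R ,
\end{equation}
where $e_*$ is the signal of $\int(\alpha^{1/2}-\tilde\sa^{1/2})\dd W$.

Let $R$ have side $\eps_l=2^{-l}\eps'$, and let $\lesssim$ refer to $\eps_l$. Split
\[
\sa_R-\sa_{\hat R}=\big[a^{(\ell_R)}(X^R)-a^{(\ell_R)}(X^{\hat R})\big]+(a^{(\ell_R)}-a^{(\ell_{\hat R})})(X^{\hat R}).
\]
Lemma \ref{lem:nested} bounds the first term. The second vanishes unless $\ell_{\hat R}\lesssim\eps_l$. In that case Proposition \ref{prop:avg}(a) and Lemma \ref{lem:cell}(i) bound its $[\cdot]_{k,R}$-norm by $\lesssim\sqrt{\eps_l}\,2^{k/2}$. Thus
\[
[\sa_R-\sa_{\hat R}]_{k,R}\lesssim\sqrt{\eps_l}\,2^{3k/4}.
\]
Since $\xi_R$ is independent of these fields, Lemma \ref{lem:cell}(ii) shows that the term indexed by $R$ in \eqref{telescope} has $\|\cdot\|_R$-norm $\lesssim\sqrt{\eps_l}$. By Lemma \ref{lem:cell}(iii), the sum at depth $l$ has $L^p$ norm at most $C_{p,\kappa}\eps_l^{1/2-\kappa}$. These bounds add up to $C_{p,\kappa}\eps'^{\,1/2-\kappa}$, uniformly in $r$.

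It remains to treat $e_*$. The Burkholder--Davis--Gundy inequality bounds the $L^p$ norm of $\|e_*\|_{Q'}$ by $C_p$ times that of $\|\alpha-\tilde\sa\|$. For $z$ in a square $R$ of depth $r$,
\[
\|a^{(\ell_R)}(X_z)-\sa_R(z)\|_p\le C_p\eps_r/\ell_R\to0\quad\text{as }r\to\infty .
\]
If $v>0$, then $a^{(\ell_R)}(X_z)=\alpha_z$ for large $r$. If $v=0$, then $a^{(\ell_R)}(X_z)\to\alpha_z$ almost surely, by \eqref{density}. So we can choose $r$ such that the $L^{1/\eps'}(\Omega)$ norm of $\|e_*\|_{Q'}$ is at most $\eps'$. Its higher moments are bounded by constants, so $\|e_*\|_{Q'}\lesssim\eps'$. For $v>0$ the choice of $r$ depends only on $v$ and $\eps'$, and not on the data.
\end{proof}

\subsection{The coupling}

\begin{proof}[Proof of Proposition \ref{prop:couple}]
All quantities below are multiplied by $1_G$. We take $\nu<1/50$, so that $\hat a$ is mollified at a scale larger than $\eps^{11/10}$. Put $\sa^X_{Q'}=\hat a(X^{Q'})$ and
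\[
\mathsf R^X_{Q'}=\big(L_{Q'}(\sa^X_{Q'})-L_{Q'}(\sa^X)\big)\xi^X_{Q'},
\]
and define the same objects for $Y$. By Proposition \ref{prop:gauss}, for both processes,
\begin{equation}\label{decomp}
N_{Q'}=\mathsf G|_{Q'}+\mathsf R_{Q'}+e_{Q'},\qquad\|e_{Q'}\|_{Q'}\lesssim\sqrt{\eps/n}.
\end{equation}
By Lemma \ref{lem:cell}(iii), $\|\sum e_{Q'}\|_Q\lesssim\sqrt{\eps/n}\le\eps^{1/2+2\nu}\le\mu$. It remains to compare the terms $\mathsf G$ and the terms $\mathsf R$.

\smallskip
\textbf{Step 1: the entry covariances.} Let $\phi=\sa^Y-\sa^X$. Let $R$ be either $Q$, with $n'=1$, or one of the $Q'$, with $n'=n$. We claim that
\begin{equation}\label{entry}
[\phi]_{k,R}\lesssim n'\mu\,2^{7k/8}.
\end{equation}
Put $h=\eta^{1/2}2^{-k/4}$. If $h<\eps$, then $\mu2^{3k/8}\ge1$ and \eqref{entry} is trivial. Otherwise let $r=\lceil h/\eps\rceil$, and use \eqref{mismatch} with $U^1=Z_{1,1}+Z^1$, $U^2=Z^2$ and $V=V_r^2$.

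Normalized norms on a side of $R$ are at most $\sqrt{n'}$ times those on the side of $Q$. We bound the last term of \eqref{mismatch} by Proposition \ref{prop:avg}(c), with lag $r\eps/2$, $\zeta=V_r^21_{\{\|V_r^2\|\le\delta\}}$ and $\Upsilon=\sqrt\eps\,\delta$. With \eqref{close} this gives
\[
\|\phi_{k,0}\|\lesssim n'\rho\big(\eta+\sqrt{2^kh}+\eta h^{-3/2}\big)\le3n'\mu\,2^{3k/8},\qquad\|\phi_{k,k}\|\lesssim n'\eta\rho\,2^{k/2}.
\]
The bound for $\phi_{0,k}$ is symmetric, and Lemma \ref{lem:cell}(i) gives \eqref{entry}.

\smallskip
\textbf{Step 2: the Gaussian terms.} We have $\mathsf G^Y-\mathsf G^X=(\tilde L(\sa^Y)-\tilde L(\sa^X))\xi^*$, with $\xi^*$ independent of $\Pc$. Apply Lemma \ref{lem:cell}(ii) to the members of the chain defining $\tilde L$. The restriction of $\mathsf G^Y-\mathsf G^X$ to $\Hc_k^Q$ has norm $\lesssim\mu2^{7k/8}$ for $k\le m$. For $k\ge m$, its restriction to $\Kc_k\supset\Hc_k^Q$ has norm
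\begin{equation}\label{Kbound}
\lesssim n^2\mu\,2^{7k/8},
\end{equation}
because the matrix of $\phi$ on $\Kc_k$ is block diagonal with $n^2$ blocks. Therefore
\[
\|\mathsf G^Y-\mathsf G^X\|_Q\lesssim\mu(1+n^22^{-m/16})=2\mu .
\]

\textbf{Step 3: the corrections at fine levels.} By Lemmas \ref{lem:nested} and \ref{lem:cell}(ii), for both processes,
\begin{equation}\label{Rbound}
|\mathsf R_{Q'}|_{k,Q'}\lesssim\sqrt{n\eps}\,2^{3k/4}.
\end{equation}
So the levels $k>m$ contribute $\lesssim n^{3/2}\sqrt\eps\,2^{-3m/16}\le\sqrt{\eps/n}\le\mu$ to $\|\sum\mathsf R_{Q'}\|_Q$.

\smallskip
\textbf{Step 4: the corrections at coarse levels.} We write $n^{O(1)}$ for powers of $n$ whose exponent is an absolute constant, independent of $\nu$. Recall that $2^m=n^{32}$ and $\mu\le\sqrt\eps$. We shall prove
\begin{equation}\label{coarse}
|\mathsf R^X_{Q'}-\mathsf R^Y_{Q'}|_{m,Q'}\lesssim n^{O(1)}\eps^{9/16}.
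\end{equation}

By Lemma \ref{lem:nested} and \eqref{entry}, any two of the four fields $\sa^X_{Q'}$, $\sa^X$, $\sa^Y_{Q'}$, $\sa^Y$ differ by $\lesssim n^{O(1)}\sqrt\eps$ in $[\cdot]_{m,Q'}$. Together with \eqref{Kbound}, this gives
\[
|\xi^X_{Q'}-\xi^Y_{Q'}|_{m,Q'}\lesssim n^{O(1)}\sqrt\eps,\qquad|\xi^X_{Q'}|_{m,Q'}\lesssim n^{O(1)}.
\]
By Lemma \ref{lem:cell}(ii), the left-hand side of \eqref{coarse} is $\lesssim n^{O(1)}\eps$ plus $\lesssim n^{O(1)}$ times the $[\cdot]_{m,Q'}$-norm of $\mathcal D\hat a$, where
\[
\mathcal D\varphi=\varphi(X^{Q'})-\varphi(X^Q)-\varphi(Y^{Q'})+\varphi(Y^Q).
\]
By Lemma \ref{lem:cell}(i) it therefore suffices to show, for each rectangle $R=I\times J$ of the $2^m\times2^m$ grid of $Q'$, that
\begin{equation}\label{double}
\eps^{-2}\int_R\mathcal D\hat a\,\dd z\lesssim n^{O(1)}\eps^{9/16}.
\end{equation}

Put $\ell_1=\eps^{25/32}$ and $\varphi=a^{(\ell_1)}$. Apply Proposition \ref{prop:avg}(b) to each of the four frozen fields. The contribution of $\hat a-\varphi$ to \eqref{double} is $\lesssim\ell_1^2/\eps=\eps^{9/16}$.

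To treat $\varphi$, let $U=X^{Q'}-X^Q$, $U'=Y^{Q'}-Y^Q$ and $\bar Z=Y^Q-X^Q$. By \eqref{decomp}, \eqref{Kbound} and \eqref{Rbound}, we have $\|N^X_{Q''}-N^Y_{Q''}\|_{Q''}\lesssim n^{O(1)}\sqrt\eps$ for each of the $n^2$ squares $Q''$. The drift adds at most $\eps^2$ to any rectangular increment. So \eqref{UU} and Lemma \ref{lem:cell}(iv) give
\[
\|U-U'\|\lesssim n^{O(1)}\eps^{3/2}.
\]
Taylor's formula yields
\[
\mathcal D\varphi=-\nabla^2\varphi(X^Q)[\bar Z,U]+O\big(\ell_1^{-1}|U-U'|\big)+O\big(\ell_1^{-3}|\bar Z||U|(|\bar Z|+|U|)\big).
\]
We have $\sup|U|\lesssim\eps$, and $\|\bar Z\|\le\delta\le\eps$ on $Q$. Hence the two remainders contribute $\lesssim n^{O(1)}\eps^{23/32}$ and $\lesssim\eps^{21/32}$ to \eqref{double}.

In the main term, $\bar Z$ is the sum of a function of $s$ and a function of $t$. Consider the function of $s$; the other is symmetric. Cut $J$ into intervals of length at most $w=\eps^{41/32}$, using at most $\eps/w+1$ of them, and freeze the variable $t$ in $U$ on each interval. By \eqref{Ubound}, freezing costs
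\[
\lesssim\eps\,\ell_1^{-2}\sqrt{\eps w}=\eps^{37/64}.
\]
On each interval apply the bound $\mathrm{Av}(\nabla^2\varphi)\lesssim\ell_1^{-1}$. The frozen term then contributes
\[
\lesssim\eps^2\ell_1^{-1}w^{-1/2}=\eps^{37/64}.
\]
All these exponents exceed $9/16$. This proves \eqref{double} and \eqref{coarse}.

Summing \eqref{coarse} over $Q'$, the levels $k\le m$ contribute $\lesssim n^{K_0}\eps^{9/16}$ to $\|\sum(\mathsf R^X_{Q'}-\mathsf R^Y_{Q'})\|_Q$, where $K_0$ is an absolute constant. We now fix $\nu<1/50$ so small that $(4K_0+2)\nu\le1/16$. Then $n^{K_0}\eps^{9/16}\le C\eps^{1/2+2\nu}\le C\mu$, which completes the proof.
\end{proof}

\appendix
\section{Some auxiliary results}

\begin{lemma}\label{lem:reduce}
Existence and the uniqueness statements of Theorems \ref{thm:main} and \ref{thm:brown} follow from the case $b=0$, $\sigma=a^{1/2}$.
\end{lemma}

\begin{proof}
Let $u$ be a bounded adapted vector field. Put $\mathcal E_D=\exp(-\int_Du\cdot\dd W-\frac12\int_D|u|^2\dd z)$ and $\dd\Q=\mathcal E_{\T^2}\dd\Pb$. If $D=]s_0,T]\times]t_0,T]$, then $\mathcal E_{D^c}$ is $\F^*_{s_0,t_0}$-measurable and $\mathcal E_D$ has conditional mean one. Girsanov's theorem in the filtration $(\F^*_{s_0,t})_t$ then shows that $W+\int u\,\dd z$ is an $(\F_{s,t})$-Brownian sheet under $\Q$. Similarly, L\'evy's theorem shows that $\int O_z\dd W_z$ is an $(\F_{s,t})$-Brownian sheet if $O_z$ is adapted and orthogonal.

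Take $u=\sigma^{-1}b$ and $O=a^{-1/2}\sigma$; in Theorem \ref{thm:brown} take $u=0$ and $O=I$ on $\Lc_\tau$. These two operations turn a weak solution into one with $b=0$ and $\sigma=a^{1/2}$, and they can be reversed. The density
\[
\frac{\dd\Pb}{\dd\Q}=\exp\Big(\int a^{-1}b\cdot\dd X-\frac12\int b\cdot a^{-1}b\,\dd z\Big)
\]
is a functional of $X$ determined by its law under either measure. The density on $\F^*_{\tau,\tau}$ is the same expression over $\Lc_\tau$. Hence equality of laws, on $\T^2$ or on $\Lc_\tau$, passes from one measure to the other.
\end{proof}

\begin{lemma}\label{lem:exist}
The equations in Theorems \ref{thm:main} and \ref{thm:brown} have weak solutions.
\end{lemma}

\begin{proof}
We follow Krylov's argument \cite{Kr}, with \eqref{density} in place of his estimate. By Lemma \ref{lem:reduce} we may take $b=0$ and $\sigma=a^{1/2}$. Let $X^v\in\Sf$ be the strong solution with coefficient $\sigma_v=(a^{(v)})^{1/2}$, replaced by the identity on $\Lc_\tau$ in the case of Theorem \ref{thm:brown}.

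The laws of $(X^v,W)$ are tight. By Skorokhod's theorem we may assume that a subsequence of copies $(X^v,W^v)$ converges almost surely to some $(X,W)$. Independence is preserved in the limit, so $W$ is a Brownian sheet for the filtration generated by $(X,W)$. The bound \eqref{density} also passes to the limit.

For fixed $v_0>0$, $\int\sigma_{v_0}(X^v)\dd W^v\to\int\sigma_{v_0}(X)\dd W$ in probability. Since $\sigma_v\to\sigma$ boundedly and almost everywhere, \eqref{density} and tightness give
\[
\lim_{v_0\to0}\limsup_{v\to0}\E\int\big(|\sigma_v-\sigma_{v_0}|^2(X^v_z)+|\sigma-\sigma_{v_0}|^2(X_z)\big)\dd z=0 .
\]
Hence $X$ solves the equation.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin and R.~Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BHR} F.~Bechtold, F.~A.~Harang and N.~Rana, Non-linear Young equations in the plane and pathwise regularization by noise for the stochastic wave equation, arXiv:2206.05360.

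\bibitem{BDM} A.-M.~Bogso, M.~Dieye and O.~Menoukeu-Pamen, Path-by-path uniqueness of multidimensional SDE's on the plane with nondecreasing coefficients, arXiv:2112.00393.

\bibitem{BDMP} A.-M.~Bogso, M.~Dieye, O.~Menoukeu-Pamen and F.~Proske, Smoothness of solutions of hyperbolic stochastic partial differential equations with $L^\infty$-vector fields, arXiv:2212.08466.

\bibitem{BMP} A.-M.~Bogso, O.~Menoukeu Pamen and F.~Proske, Strong solutions of fractional Brownian sheet driven SDEs with integrable drift, arXiv:2307.09086.

\bibitem{Ca} R.~Cairoli, Sur une \'equation diff\'erentielle stochastique, \emph{C. R. Acad. Sci. Paris S\'er. A} 274 (1972), 1739--1742.

\bibitem{CW} R.~Cairoli and J.~B.~Walsh, Stochastic integrals in the plane, \emph{Acta Math.} 134 (1975), 111--183.

\bibitem{Da} A.~M.~Davie, Uniqueness of solutions of stochastic differential equations, \emph{Int. Math. Res. Not.} (2007), rnm124.

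\bibitem{DR} A.~Debussche and M.~Romito, Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise, \emph{Probab. Theory Related Fields} 158 (2014), 575--596.

\bibitem{FP} N.~Fournier and J.~Printems, Absolute continuity for some one-dimensional processes, \emph{Bernoulli} 16 (2010), 343--360.

\bibitem{HMS} M.~Hairer, J.~C.~Mattingly and M.~Scheutzow, Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations, \emph{Probab. Theory Related Fields} 149 (2011), 223--259.

\bibitem{Han1} Y.~Han, Stochastic wave equation with H\"older noise coefficient: well-posedness and small mass limit, arXiv:2305.04068.

\bibitem{Han2} Y.~Han, Stochastic heat equation with nondegenerate H\"older diffusion coefficient: uniqueness below the three-fourth threshold, arXiv:2608.01279.

\bibitem{Han3} Y.~Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime, arXiv:2611.07310.

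\bibitem{Ka} O.~Kallenberg, \emph{Foundations of Modern Probability}, 2nd ed., Springer, 2002.

\bibitem{Kr} N.~V.~Krylov, \emph{Controlled Diffusion Processes}, Springer, 1980.

\bibitem{KS} A.~Kulik and M.~Scheutzow, Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach, \emph{Ann. Probab.} 48 (2020), 3041--3076.

\bibitem{Le} K.~L\^e, A stochastic sewing lemma and applications, \emph{Electron. J. Probab.} 25 (2020), paper no.~38.

\bibitem{MP} L.~Mytnik and E.~Perkins, Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case, \emph{Probab. Theory Related Fields} 149 (2011), 1--96.

\bibitem{Na} N.~Nadirashvili, Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 24 (1997), 537--550.

\bibitem{NT} D.~Nualart and S.~Tindel, Quasilinear stochastic hyperbolic differential equations with nondecreasing coefficient, \emph{Potential Anal.} 7 (1997), 661--680.

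\bibitem{Sa} M.~V.~Safonov, Nonuniqueness for second-order elliptic equations with measurable coefficients, \emph{SIAM J. Math. Anal.} 30 (1999), 879--895.

\bibitem{SV} D.~W.~Stroock and S.~R.~S.~Varadhan, \emph{Multidimensional Diffusion Processes}, Springer, 1979.

\bibitem{Ye81} J.~Yeh, Existence of strong solutions for stochastic differential equations in the plane, \emph{Pacific J. Math.} 97 (1981), 217--247.

\bibitem{Ye85} J.~Yeh, Existence of weak solutions to stochastic differential equations in the plane with continuous coefficients, \emph{Trans. Amer. Math. Soc.} 290 (1985), 345--361.

\end{thebibliography}

\end{document}
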